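\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\C{\mathbb C}\def\P{\mathbb P}\def\rd{\mathrm d}\def\ddc{\mathrm{dd}^c}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cF{\mathcal F}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\eps{\epsilon}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[On the Green--Griffiths--Lang conjecture]{On the Green--Griffiths--Lang conjecture for smooth surfaces of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Green--Griffiths--Lang conjecture holds for every smooth surface of sufficiently large degree in $\P^3$. No genericity assumption is made.
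\end{abstract}
\maketitle

\section{Introduction}

We work over $\C$. An \emph{entire curve} is a nonconstant holomorphic map from $\C$. Rational and elliptic curves are allowed to be singular.

\begin{conjecture}[Green--Griffiths \cite{GG}, Lang \cite{Lang}]\label{conj}
All entire curves in a projective variety of general type lie in one proper closed subset.
\end{conjecture}

The conjecture is open for surfaces. We prove:

\begin{theorem}\label{main}
There is an integer $d_0$ such that every smooth surface $S\subset\P^3$ of degree $d\ge d_0$ has only finitely many rational and elliptic curves, and their union contains every entire curve in $S$.
\end{theorem}

The proof does not give a value for $d_0$. Brody's lemma and passage to a cyclic cover of $\P^2$ give:

\begin{corollary}
Let $d\ge d_0$. A smooth surface of degree $d$ in $\P^3$ is Kobayashi hyperbolic if and only if it contains no rational or elliptic curve. All entire curves in the complement of a smooth plane curve of degree $d$ lie in one algebraic curve.
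\end{corollary}

F. Bogomolov \cite{Bog} and M. McQuillan \cite{McQ1} proved Conjecture \ref{conj} for surfaces with $c_1^2>c_2$, which excludes those in $\P^3$. Very general surfaces in $\P^3$ were treated by McQuillan \cite{McQ2} for $d\ge36$, by J.-P. Demailly and J. El Goul \cite{DEG} for $d\ge21$ and by M. P\u aun \cite{Pau} for $d\ge18$. For general hypersurfaces of any dimension see \cite{DMR,Bro}. These results do not decide the conjecture for a given surface. A. Nadel \cite{Nad} treated special surfaces using meromorphic connections. McQuillan has announced results for all surfaces with enough $2$-jet differentials, based on a theory of foliations by curves \cite{McQ3}. We know of no published proof of them and do not use them.

\subsection{Overview}
In \S\ref{jets} we redo the intersection computation of \cite{DEG} with no assumption on the Picard group. It proves the theorem unless $S$ carries a projective connection with few poles. In \S\ref{flat} we show that $S$ is then totally geodesic for a flat connection whose degree is bounded \emph{independently of $d$}.

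The second part of the paper treats these surfaces, whose geodesics are in general transcendental. As in \cite{McQ1,Bru}, we attach a closed current to an entire geodesic. A definite fraction of its mass lies outside any curve of degree $O(d^2)$ (Lemma \ref{mass}). But we find one such curve outside of which the fraction is $O(1/d)$ (Proposition \ref{slope}). The reason is that a connection of bounded degree with a polynomial solution of degree $d$ is irregular or has a large exponent, and this forces closed currents to be highly tangent to a formal subvariety. This is proved in \S\S\ref{expo}--\ref{inv}.

\section{The second jet space of $S$}\label{jets}

Let $S=\{F=0\}$, let $H$ be the hyperplane class and $K=(d-4)H$. We omit pull-backs from the notation. Let $\pi:X_1\to S$ be the bundle of tangent directions and $u=c_1(\cO(1))$. The class $A=u+2H$ is globally generated and $A+H$ is ample. For a divisor $G$ on $S$,
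\[A^3=2d(d-1),\qquad A^2G=d\deg G,\qquad AHG=\deg G.\]
Let $p:X_2=\P(V)\to X_1$ be the next stage of the Semple tower \cite{Dem}, where $0\to T_{X_1/S}\to V\to\cO(-1)\to0$. Let $u_2$ be its tautological class and $W=u_2+2u$. The section $D=\P(T_{X_1/S})$ has class $W-3u$, and $W-K$ is trivial on it. The class $B=W+6H$ is nef \cite{Div}, and
\begin{equation}\label{rel}(B-3A)(B-(d+2)H)=0.\end{equation}

An entire curve $f$ has lifts $f_i:\C\to X_i$, and $f_2(\C)\not\subset D$. Replacing $f$ by $f\circ\sin$, we assume it is transcendental. Write $\hgt(r,\cdot)$ for the Nevanlinna characteristic. The tautological inequality \cite{McQ1} bounds $\hgt(r,u)$ and $\hgt(r,u_2)$ above by $o(\hgt(r,H))$, for $r$ outside a set of finite measure. Hence if $W$ is big on a subvariety $Z\subset X_2$, all $f_2$ with image in $Z$ lie in the zeros of a fixed nonzero section of $mW-H$ on $Z$.

\begin{proposition}\label{dich}
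Let $d\ge54$. Either the conclusion of Theorem \ref{main} holds for $S$, or there are a prime divisor $Z\sim W-K+G$ on $X_2$ and an effective divisor $G$ on $S$ with $Z|_D=\pi^*G$ and $\deg G<10(d-1)$.
\end{proposition}

\begin{proof}
We use Siu's bigness criterion \cite[Thm.~2.2.15]{Laz}. By \eqref{rel}, $B^4-24B^3H=d(12d^2-204d-186)>0$. So $W$ is big, and all $f_2$ lie in one divisor. Let $Z\ne D$ be a component dominating $X_1$. Then $Z\sim a(W-K)+P$, where $a\ge1$ and $P=Z|_D$ is an effective divisor on $X_1$. By \eqref{rel},
\[(B^3-18B^2H)Z=\big(9A^2+3(d-16)AH+(d+2)(d-16)H^2\big)P-ad(108d+54).\]
Suppose $W$ is not big on $Z$, so this number is $\le0$.

If $a\ge2$, the discriminant of $Z\to X_1$ is an effective divisor of class $(a-1)(a(3u-K)+2P)$. Intersecting with $A^2$ gives $2A^2P\ge ad^2(d-4)$, and the number is positive. So $a=1$. Write $P\sim jA+G$ with $j\ge0$. From $A^2P\ge0$ we get $\deg G\ge-2jd$, so the first term above is at least $4jd(d-1)(d-16)$. Hence $j=0$, $P=\pi^*G$ and $(12d-48)\deg G\le d(108d+54)$. This is the second alternative.

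If instead $W$ is big on every such $Z$, all $f_1$ lie in one proper closed subset of $X_1$. A resolution of a component dominating $S$ is a surface of general type with a tautological foliation. Entire curves tangent to it are algebraically degenerate \cite{McQ1}. It has finitely many rational or elliptic leaves, because a foliation with infinitely many algebraic leaves has a rational first integral \cite{Jou}.
\end{proof}

\section{How to find a flat connection}\label{flat}

\begin{lemma}\label{cone}
Let $C\subset S$ be an integral curve of degree $e$. Then $eH-C$ is base point free. If an effective divisor $G$ contains $C$ with multiplicity $m$, then $m(d-1)e\le e\deg G-G\cdot C$.
\end{lemma}

\begin{proof}
Near a given point of $S$, a general cone over $C$ cuts out exactly $C$. Adjunction and $p_a(C)\le\binom{e-1}2$ give $C(eH-C)\ge(d-1)e$. Now intersect $G-mC$ with $eH-C$.
\end{proof}

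Write $F_i,F_{ij}$ for the partial derivatives. The $F_i$ form a regular sequence, so they have no syzygy with coefficients of degree less than $d-1$.

\begin{proposition}\label{conn}
If $d\ge1500$ and the second alternative of Proposition \ref{dich} holds, there are forms $g\ne0$ and $\Gamma_{ij}^k$, with $\deg g\le722$, such that $gF_{ij}=\sum_k\Gamma^k_{ij}F_k$ for all $i,j$.
\end{proposition}

\begin{proof}
Let $\mathfrak a$ be the ideal of all $g$ with $gF_{ij}\in(F_0,\dots,F_3)$ for all $i,j$. Choose $x_0$ general and let $H_0=S\cap\{x_0=0\}$. We first show that $x_0^2h\in\mathfrak a$ if $h$ vanishes on the divisor $G$.

The equation of $Z$ is a map $\sigma:V\to T_{X_1/S}(G)$. It gives a meromorphic retraction $V\to T_{X_1/S}$ with poles at most $G$. Local coordinates on $S$ give a holomorphic retraction, and the difference is a cubic form on $T_S$ with values in $\wedge^2T_S(G)$. So $Z$ is locally the geodesic equation of a torsion free connection with poles at most $G$. Exactly one connection $\nabla^S$ with these geodesics makes the $2$-form with divisor $(d-4)H_0$ parallel. It is global and has poles at most $G+H_0$.

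The symmetric tensors $\tau_k=x_0\nabla^S\rd(x_k/x_0)$ on the punctured cone $\hat S$ over $S$ have poles at most $G+2H_0$. Differentiating $F=0$ twice gives $\sum F_k\tau_k+\sum F_{ij}\rd x_i\rd x_j=0$ on $\hat S$. We have $H^1(\hat S,\cO)=0$ and an exact sequence
\[0\to\cO^4\xrightarrow{\ \cdot\,\rd F\ }\cO^{10}\to S^2\Omega_{\hat S}\to0.\]
So the $x_0^2h\tau_k$ extend to polynomial tensors, and the identity gives $x_0^2h\in\mathfrak a$.

Let $C$ be a component of $G$, of degree $e$ and multiplicity $m$. Over $C$ the map $\sigma$ is nonzero and kills $T_{X_1/S}$. It therefore gives a nonzero section of $3u-K+G$ on $\pi^{-1}C$. Intersecting with $A$ gives $G\cdot C\ge-(2d-2)e$, so $m\le11$ by Lemma \ref{cone}.

Put $s=\lceil d/2\rceil-3$. Vanishing to order $m$ along $C$ imposes at most $\binom{m+1}2(se+1)$ conditions on forms of degree $s$. So the forms $h$ of degree $s$ vanishing on $G$ have codimension at most
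\[60d(s+1)\le\tfrac{720}{s+2}\tbinom{s+3}3<\tbinom{s+3}3.\]
For nonzero elements of $\mathfrak a$ of degree less than $d/2$, the rational functions $\Gamma^k_{ij}/g$ do not depend on the element, since there are no low degree syzygies. Their least common denominator $g$ lies in $\mathfrak a$ and divides every $x_0^2h$. The multiples of a form of degree $t\le s$ have codimension at least $\frac t{s+2}\binom{s+3}3$. Hence $\deg g\le722$.
\end{proof}

Such surfaces exist. The coefficient of $t^d$ in $\prod_i(1-tx_i)^{-b_i}$ defines a smooth surface for general $b_i$, and $(x_i-x_j)F_{ij}=b_jF_i-b_iF_j$.

Let $\nabla=\rd+\Gamma/g$, a connection on the tangent bundle of $\C^4\setminus\{g=0\}$. The form $\rd F$ is horizontal. Thus the curvature and Euler's identity give low degree syzygies, and
\[\nabla\text{ is flat},\qquad\Gamma(x,v)=(d-1)g\,v.\]
For an arc $x(t)$ in $\hat S$, the vector $\nabla_tx'$ is tangent to $\hat S$. So $g\cdot x\wedge x'\wedge\nabla_tx'$ is a $2$-jet differential on $S$ with values in $\cO(\deg g+4-d)$. This is Nadel's Wronskian \cite{Nad}, and it vanishes on all entire curves \cite{Dem}. The geodesic equation $x\wedge x'\wedge\nabla_tx'=0$ defines a foliation by curves
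\[\cF:\ \cO(-1)\otimes\cO(-\deg g\,H)\to T_{X_1},\]
regular where $g\ne0$. Every $f_1$ is tangent to $\cF$ or lies in $\{g=0\}$. Since $\nabla_tx=d\cdot x'$, the line $\C\,x\wedge x'\subset\wedge^2\C^4$ is \emph{horizontal along the leaves of $\cF$}.

\section{Closed currents}

By a current we mean a closed positive current of bidimension $(1,1)$. We use the following standard facts \cite[Ch.~III]{DemB}. The restrictions of a current $T$ to a subvariety and to its complement are currents. If $T$ has no mass on an effective divisor $E$, then $E\cdot T\ge0$, and $T$ has a strict transform under modifications with center in $E$. If $T$ is supported on $\{y=0\}$, then $\rd y\wedge T=0$.

A Nevanlinna current of an entire curve is a limit of the functionals
\[\hgt(r,H)^{-1}\int_1^r\frac{\rd t}t\int_{|z|<t}\]
along radii outside the exceptional sets of Ahlfors' lemma and the tautological inequality \cite{McQ1,Bru}. It has $H\cdot T=1$, and $E\cdot T\ge0$ for every effective divisor $E$ not containing the curve. The next lemma is related to the study of the algebraic part of such currents in \cite{McQ1,Duv}.

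\begin{lemma}\label{mass}
Let $f:\C\to S$ be Zariski dense and let $C$ be the support of a divisor in $|\gamma H|$. There is a Nevanlinna current of $f_1$ whose restriction $T^\circ$ to $X_1\setminus\pi^{-1}C$ satisfies
\[A\cdot T^\circ\le2,\qquad H\cdot T^\circ\ge\frac{d-5}{d-2+\gamma}.\]
\end{lemma}

\begin{proof}
The first inequality holds because $A$ is nef and $u$ has degree $\le0$ on the whole current.

Blow up singular points of the reduced total transform of $C$ until it is a simple normal crossing divisor $E\subset\tilde S$. Then $K_{\tilde S}+E\le K+C$. Give $\tilde S$ the orbifold structure of order $m$ along $E$. Let $X'$ be its projectivized orbifold tangent bundle and $u'$ the tautological class. The orbifold derivative of $f$ has poles of order at most $1-1/m$, at the points of $f^{-1}E$. Jensen's formula and the lemma on the logarithmic derivative therefore give a Nevanlinna current $T$ on $X'$ with
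\begin{equation}\label{taut}u'\cdot T\le(1-1/m)\,E\cdot T.\end{equation}
Using the same radii on $X_1$, we have $T=T_E+T^\circ$ with $T_E$ supported over $E$.

In an orbifold chart where a component $\ell$ of $E$ is $\{w=0\}$, the part of $T$ over $\ell$ is killed by $\rd w$ and by the contact form $\rd w-\varsigma\,\rd y$. So it is vertical away from the tangent lift of $\ell$. Hence $T_E$ is a sum of tangent lifts with coefficients $\nu_\ell\ge0$ and a vertical current. On the vertical current $u'$ is nonnegative and classes from $\tilde S$ vanish. On the tangent lift of $\ell$, the class $u'$ has degree $(K_{\tilde S}+(1-1/m)E)\ell+\ell^2/m$.

The $\nu_\ell$ are bounded independently of $m$, so $\frac1m\sum\nu_\ell\ell^2\ge-1$ for large $m$. Also $(u'+2H)T^\circ\ge0$, since $u'+2H$ is generated by sections away from $E$. Now \eqref{taut} gives $K_{\tilde S}\cdot T_E-1\le(E+2H)T^\circ$. Hence
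\[d-5\le K_{\tilde S}\cdot T-1\le(K_{\tilde S}+E+2H)T^\circ\le(d-2+\gamma)H\cdot T^\circ.\qedhere\]
\end{proof}

The following is a version of l'H\^opital's rule for currents. Its measures are those of the Lelong--Jensen formula \cite[Ch.~III]{DemB}. Let $q$ be a section of a line bundle with semipositive curvature $\omega_q$ on a projective manifold, scaled so that $\xi=-\log\|q\|^2\ge1$. Let $T$ have no mass on $\{q=0\}$ and be directed almost everywhere by a field of tangent lines. A dot denotes the derivative along these lines, normalized by $\partial\xi(\dot z)=-1$. Fix a smooth convex function $\psi$, with $\psi(0)=1$, which is linear on $[0,1]$ and zero on $[2,\infty)$. Put
\[\mu_R=R^{-2}\xi\,\psi''(\xi/R)\,\rd\xi\wedge\rd^c\xi\wedge T.\]

\begin{lemma}\label{hop}
As $R\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] Let $s$ be a holomorphic section of a Hermitian vector bundle and $N>0$. On $\{\|s\|\ge\|q\|^N\}$, both $\dot z$ and $\big(\dot s-\frac{\log\|s\|}{\log\|q\|}s\big)/\|s\|$ tend to zero in $\mu_R$-measure.
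\item[(b)] Let $P$ be a section of a semipositive line bundle $L$, and suppose $T$ has no mass on $\{P=0\}$. If $\|P\|/\|q\|^n$ is bounded outside sets whose $\mu_R$-measure tends to zero, then $n\dv q\cdot T\le L\cdot T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth on $\{q\ne0\}$, with $|\varphi|/\xi$ bounded. Stokes' formula and dominated convergence give
\begin{equation}\label{jen}\int(\varphi/\xi)\,\rd\mu_R=\int\psi(\xi/R)\,\ddc\varphi\wedge T+o(1).\end{equation}
Taking $\varphi=\xi$ shows that the mass of $\mu_R$ tends to $\dv q\cdot T$.

For (b), take $\varphi=-\log(\|P\|^2+\eta\|q\|^{2n})$. The left side of \eqref{jen} has lower limit at least $n\dv q\cdot T$. The right side is at most
\[L\cdot T+n\int\frac{\eta\|q\|^{2n}}{\|P\|^2+\eta\|q\|^{2n}}\,\omega_q\wedge T+o(1).\]
Let $\eta\to0$.

For (a), note that if $\varphi\ge0$ and $\ddc\varphi\le\omega$ for a K\"ahler form $\omega$, then $(\omega-\ddc\varphi)\wedge T$ has finite mass by \eqref{jen}. Apply this to $\lambda=-\log(\|s\|^2+\|q\|^{2N+2})$, scaled to be positive. For large $\omega$, on $\{\|s\|\ge\|q\|^N\}$ the form $\omega-\ddc\lambda$ dominates the pull-back by $[s]$ of a K\"ahler form on the projectivized bundle. Since $\mu_R$ lives on $R\le\xi\le2R$, both $\dot z$ and the derivative of $[s]$ tend to zero in measure.

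Now take $\varphi=\lambda\xi/(\lambda+\xi)$. For large $\omega$, the form $\omega-\ddc\varphi$ dominates a positive multiple of $i\beta\wedge\bar\beta/(\lambda+\xi)^3$, where $\beta=\xi\partial\lambda-\lambda\partial\xi$. Finiteness of the mass gives $\int|\partial\lambda(\dot z)+\lambda/\xi|^2\,\rd\mu_R\to0$. On our set the second term inside the logarithm defining $\lambda$ is negligible, and (a) follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Suppose there is a sequence of counterexamples with $d\to\infty$. By Propositions \ref{dich} and \ref{conn}, each gives a point $(g,\Gamma)$ of a fixed affine space. Pass to a subsequence whose Zariski closure $\mathcal B$ is irreducible and which has only finitely many terms in each proper closed subset of $\mathcal B$.

Any algebraic construction made on the geometric generic point of $\mathcal B$ spreads out over a generically finite cover. It therefore specializes to almost all terms, with bounded degrees. From now on $d$ is large. The letter $c$ and the symbol $O(\cdot)$ involve positive constants \emph{independent of $d$}, which may change from line to line. The constants in $\lesssim$ may depend on $S$. Choose general coordinates and let $\cD=\{x_0g=0\}\subset\P^3$.

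\begin{proposition}\label{slope}
There is a curve $C\subset S$ of degree $O(d^2)$, containing $S\cap\cD$, such that every current $T$ on $X_1$ that is directed by $\cF$ and has no mass over $C$ satisfies
\begin{equation}\label{big}A\cdot T\ge c^{-1}d\,H\cdot T.\end{equation}
\end{proposition}

We have $h^0(S,\gamma H)\ge d\gamma^2/4$ for $\gamma\ge2d$. Hence
\begin{equation}\label{fit}\parbox{.85\textwidth}{any reduced curve of degree $O(d^2)$ and any $O(d^3)$ points on $S$ lie on a divisor in $|\gamma H|$ with $\gamma=O(d)$.}\end{equation}
So we may take $C$ to be the support of such a divisor.

Proposition \ref{slope} implies the theorem. If $f$ were Zariski dense, Lemma \ref{mass} would give $H\cdot T^\circ\ge c^{-1}$, while \eqref{big} gives $H\cdot T^\circ\le c/d$. So every entire curve lies in a rational or elliptic curve. The lift $\ell\subset X_1$ of such a curve has $A\cdot\ell\le2H\cdot\ell$, and it is a leaf of $\cF$ unless it lies over $\cD$. By \eqref{big} it lies over $C$. So $S$ is not a counterexample.

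The proposition follows in turn from the next two lemmas. Take for $C$ the union of $S\cap\cD$, $S\cap\{h=0\}$, the curves $C_Y$, and the images of the components of $\{P=0\}$ that do not dominate $S$. These images have total degree at most $AH\dv P=O(d^2)$.

\begin{lemma}\label{aux}
There are a form $h$ of degree $O(1)$ and a nonzero section $P$ of $O(1)A+O(d)H$ on $X_1$ such that \eqref{big} holds for all currents directed by $\cF$ with no mass on $\{x_0ghP=0\}$.
\end{lemma}

\begin{lemma}\label{surf}
For each component $Y$ of $\{P=0\}$ dominating $S$ there is a curve $C_Y\subset S$ of degree $O(d^2)$ such that \eqref{big} holds for all currents directed by $\cF$, supported on $Y$, with no mass over $C_Y$.
\end{lemma}

\section{Two groups of exponents}\label{expo}

In this section we prove Lemma \ref{aux}. Restricting $\nabla$ to $x_0=1$ gives a flat connection on the trivial rank four bundle $\cV$ over $\P^3\setminus\cD$. Let $\cE=\wedge^2\cV$.

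\begin{lemma}\label{model}
After passing to a subsequence, we can find the following data, of bounded degree:
\begin{itemize}
\item a component $Q=\{q=0\}$ of $\cD$, and a form $h$ prime to $q$ which vanishes on the other components;
\item \'etale coordinates $t,y_1,y_2$ on $U=\{h\ne0\}$, with $t$ an equation of $Q$;
\item a frame of $\cE$ on $U\setminus Q$, and a constant projector $\Pi\ne0,1$ in this frame.
\end{itemize}
Moreover one of the following holds.
\begin{enumerate}
\item[(I)] The connection matrix is $\rd\phi\cdot\Pi+\Omega$. Here $\phi$ is $t^{-\rho}$ times a unit on $U$, $\rho\ge1$, and $\Omega$ has at most a logarithmic pole along $Q$.
\item[(II)] The frame is a frame over $U$ of a logarithmic extension $\bar\cE$ to a log resolution $M\to\P^3$ of $\cD$, which is an isomorphism over $U$. The residue along $Q$ is a constant matrix commuting with $\Pi$. Its spectra on the image and on the kernel of $\Pi$ are at distance $\delta\ge c^{-1}d$. Along each boundary component, the eigenvalues of the residue differ by at most $c\delta$.
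\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity, $\nabla$ is regular along $x_0=0$. Suppose the generic member is irregular along a component $Q$. Formally at the generic point of $Q$, the bundle $\cV$ is the direct sum of a regular part, which has a logarithmic frame, and a purely irregular part \cite{ABC}. We claim the latter has rank one.

Suppose not. The iterates of $\nabla_{t\partial_t}$ applied to the standard frame generate a module that contains the irregular part. So boundedly many of them generate $t^{-1}\zeta^1$ and $t^{-1}\zeta^2$, for polynomial vectors $\zeta^1,\zeta^2$ that are independent modulo $q$. This specializes. As $\rd F$ is horizontal and holomorphic, $\rd F(\zeta^1)$ and $\rd F(\zeta^2)$ vanish on $Q$. For general constant vectors $e_1,e_2$, the equations $\rd F(e_1)=\rd F(e_2)=0$ define $(d-1)^2\deg q$ distinct points of $Q$. They all lie on the curve $\det(\zeta^1,\zeta^2,e_1,e_2)=0$ of $Q$. This curve has bounded degree, so it contains only $O(d)$ of them. This proves the claim.

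The connection form of the rank one summand is closed, so it is the sum of an exact form $\rd\phi$ and a logarithmic form. Let $\Pi$ project $\cE$ onto the tensor product of the two summands. Approximating the formal frame by a rational one gives (I).

Otherwise the generic member is regular along every component of $\cD$. Then $\cV$ has a logarithmic extension $\bar\cV$ to a log resolution $M$ \cite[II.4--5]{Del}. Put $\bar\cE=\wedge^2\bar\cV$. For a boundary component $E$, let $\Delta(E)$ be the diameter of the spectrum of $\Res_E$ on $\bar\cE$, and put $\Delta=\sum\Delta(E)E$.

On a general line of $\P^3$, the form $\rd F$ spans a horizontal subbundle of $\bar\cV^*$ of degree $-d+O(1)$, whereas $\deg\bar\cV=O(1)$. The residue theorem gives $\max\Delta(E)\ge c^{-1}d$. Pass to a subsequence on which $\Delta/\max\Delta(E)$ converges to a divisor $\Delta_\infty$.

Suppose $\Delta_\infty$ is exceptional over $\P^3$. Then $\Delta_\infty\cdot\ell<0$ for a curve $\ell$ lying in exactly one boundary component $E$ \cite[Lemma 3.6.2]{BCHM}. Apply the residue formula for first Chern classes (cf. \cite[App.~B]{EV}) to the determinant of a generalized eigenbundle of $\Res_E$, with eigenvalue $\lambda$. It says that the slope of this eigenbundle on $\ell$ is $-\lambda\,E\cdot\ell-\sum\lambda_z$. Here $z$ runs over the intersections of $\ell$ with the other components, counted with multiplicity, and $\lambda_z$ is an average of eigenvalues of the residue there. These slopes are bounded. Subtracting the formulas for two eigenvalues at distance $\Delta(E)$ gives $\Delta\cdot\ell\ge-c$, a contradiction.

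So $\Delta_\infty$ contains a component $Q$ of $\cD$. Put $\Res_Q$ in Jordan form over a dense open subset of $Q$. Its eigenvalues split into two groups at distance at least $\Delta(Q)/5$. This gives (II).
\end{proof}

In case (I) let $M=\P^3$, let $\bar\cE$ be trivial in the given frame, and put $\delta=d$. In case (II) put $\rho=0$. Fix an integer $k\le\delta/4$ with $c^{-1}d\le k\le d$. By the degree of a function on $U$ we mean its order of pole along $h$.

\begin{lemma}\label{idem}
There is a matrix $\Theta=\sum_{j<k}t^j\Theta_j$ over $\cO(U)$, with $\Theta_0=\Pi$ and $\deg\Theta_j\le cj$, such that $\Theta^2-\Theta$ and $\nabla\Theta$ vanish modulo $t^{k-c}$.
\end{lemma}

\begin{proof}
Write $\partial=t^{\rho+1}\nabla_{\partial_t}=t^{\rho+1}\partial_t+\Lambda+t\Lambda'$, where $\Lambda$ is a unit times $\Pi$ in case (I) and is the residue in case (II). Let $\mathcal S_j=[\Lambda,\cdot\,]$ in case (I) and $\mathcal S_j=[\Lambda,\cdot\,]+j$ in case (II). For $|j|\le k$, the operator $\mathcal S_j$ is invertible on matrices that are block off-diagonal for $\Pi$, and its inverse has bounded degree.

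Treat $t$ as an indeterminate and solve $\Theta^2=\Theta$, $[\partial,\Theta]=0$ order by order. The first equation determines the diagonal blocks of $\Theta_j$, and the second determines the off-diagonal blocks through $\mathcal S_j$. The remaining blocks of the equations hold automatically, because $\Theta^2-\Theta$ commutes with $\Theta$ and a derivative of an idempotent is off-diagonal. Induction gives $\deg\Theta_j\le cj$.

By flatness, $\Xi=\nabla_{\partial/\partial y_i}\Theta$ satisfies $[\partial,\Xi]\equiv0$ and $\Theta\Xi+\Xi\Theta\equiv\Xi$ modulo $t^{k-c}$. A leading coefficient of $\Xi$ of order $j<k-c$ would be off-diagonal and killed by $\mathcal S_j$. So there is none.
\end{proof}

Put $\Theta^+=\Theta$ and $\Theta^-=1-\Theta$. Consider the linear map $v\mapsto\Theta^\pm(x\wedge v)$. If it vanishes to order $j\le k/2$ along $Q$, then applying $\nabla$ shows that $\Theta^\pm(\rd x\wedge v)$ vanishes to order $j-c$. Hence so does $\Theta^\pm$, and $j\le c$. Take a coordinate of this map of least order, divide it by the corresponding power of $t$, and clear denominators by a power of $h$. We obtain a twisted $1$-form $\theta^\pm$ on $\P^3$ of degree $O(d)$. Modulo $q$, it is a power of $h$ times a nonzero twisted $1$-form $\theta^\pm_0$ of bounded degree.

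Let $\theta=h^k\theta^+\theta^-$, a section of $2A+O(d)H$ on $X_1$. If $\theta_0^\pm$ kills $T_S$ along a curve, it gives a section of $\cO(c-d)$ there, so it vanishes on that curve. Thus the components of $S\cap Q$ over which $\theta$ vanishes identically have bounded total degree. By Lemma \ref{cone} their multiplicities in $\dv q$ are bounded. So on $S$ we can write
\[q=q_0q_1,\qquad R_i=\dv q_i,\qquad\deg R_0\le c,\]
where $q_1,\theta$ is a regular sequence on $X_1$.

Choose a smooth model of $X_1$, unchanged where $qh\ne0$, which maps to $M$ and on which the line $\C\,x\wedge v$ extends to a subbundle of $\bar\cE$. We apply Lemma \ref{hop} on this model.

\begin{lemma}\label{thin}
There is $\eps>0$, independent of $d$, with the following property. If $T$ is directed by $\cF$ and has no mass on $\{qh=0\}$, then $\|\theta\|\lesssim\|q\|^{\eps k}$ outside sets whose $\mu_R$-measure tends to zero.
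\end{lemma}

\begin{proof}
The bound is clear where $\|h\|\le\|q\|^\eps$, so consider the region $\|h\|>\|q\|^\eps$. There, for small $\eps$, the terms $t^j\Theta_j$ with $j\ge1$ tend to zero with $q$. Also $\Theta^2-\Theta$ and $\nabla\Theta$ are $\lesssim\|q\|^{k/2}$.

Let $e$ be a local generator of the line $\C\,x\wedge v$, and put $s^\pm=\Theta^\pm e$. If one of the $s^\pm$ has norm at most $\|q\|^{k/4}$, then $\|\theta\|\lesssim\|q\|^{k/5}$. So suppose that both have larger norm on sets whose measure does not tend to zero. Apply Lemma \ref{hop}(a) to $q$, to the factors of $h$, to the $s^\pm$ multiplied by a power of $h$, and in case (II) to the equations of the boundary components. We find a convergent sequence of such points, with $q\to0$, along which
\[\dot z\to0,\qquad\dot s^\pm=\nu^\pm s^\pm+o(\|s^\pm\|),\qquad0\le\nu^\pm\le k/4.\]
Let $N$ be the connection matrix evaluated on $\dot z$, in a frame of $\bar\cE$ near the limit point $z\in M$. The line is horizontal along $\cF$, so $\nabla_{\dot z}e=\kappa e$ for some scalar $\kappa$. Therefore
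\begin{equation}\label{eig}Ns^\pm=(\kappa-\nu^\pm)s^\pm+o(\|s^\pm\|).\end{equation}
Since $\Theta$ is nearly idempotent, the directions of $s^+$ and $s^-$ tend to the image and the kernel of $\Pi$ respectively.

In case (I), $\Omega(\dot z)\lesssim\|h\|^{-c}$, while Lemma \ref{hop}(a) gives $|\dot\phi|\gtrsim\|q\|^{-1/2}$. So $N/\dot\phi\to\Pi$. By \eqref{eig}, $\kappa/\dot\phi$ tends to both $1$ and $0$, which is absurd.

In case (II), $\Pi$ extends along the strict transform of $Q$ as a spectral projector of $\Res_Q$. Lemma \ref{hop}(a) gives $N\to\sum_E\nu_E\Res_E(z)$, where $\nu_E$ is the limit of $\log\|E\|/\log\|q\|$. Since $h$ vanishes on every $E\ne Q$, these have $0\le\nu_E\le\eps$, and $\nu_Q\ge1-c\eps$. The residues commute. So for small $\eps$, the spectra of $\lim N$ on the image and the kernel of $\Pi$ are at distance at least $\delta/2\ge2k$. By \eqref{eig} they are at distance at most $k/4$, a contradiction.
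\end{proof}

\begin{proof}[Proof of Lemma \ref{aux}]
Assume $\eps\le1/2$, and fix a bounded integer $r$ with $\eps kr\ge5d$. Let $L=aA+2dH$, where $a$ is a constant to be chosen and $d$ is large compared with $a$. The constants $c$ below do not depend on $a$.

We have $K_{X_1}=(2d-4)H-2A$. Kodaira vanishing and Riemann--Roch give
\[h^0(L)=\tfrac{d^3}6\Big(7\tbinom{a+2}2-\tbinom{a+1}2+o(1)\Big)\ge a^2d^3/2.\]
We claim that lying in the ideal sheaf $(q_0^{10d})$, or in $(q_1^{kr},\theta^r)$, imposes at most $cad^3$ conditions on $H^0(L)$.

For the first ideal, filter the quotient by $O(d)$ sheaves $S^a(\Omega_S(2))\otimes\cO(2dH-R')|_\ell$. Here $\ell$ is a component of $R_0$ and $0\le R'\le10dR_0$. We have $\ell^2\ge-cd$, so $R'\cdot\ell\ge-cd^2$. As $\Omega_S(2)$ is globally generated, each sheaf has at most $cad^2+ca^2d$ sections.

For the second ideal, let $J=\{q_1=\theta=0\}$. Filter the quotient by the $kr^2$ sheaves $\cO_J(L-iR_1-j\dv\theta)$, with $i<kr$ and $j<r$. The classes $\dv\theta$ and $R_1+cH$ are base point free, the latter by Lemma \ref{cone}. So each sheaf embeds in $\cO_J(L')$, where $L'=L+cdH$. As $R_0+cdH$ is nef, we may take $c$ so large that Kodaira vanishing applies to all terms of the Koszul resolution of $\cO_J(L')$. Then
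\[h^0(\cO_J(L'))=R_1\cdot\dv\theta\cdot\big(L'-\tfrac12(K_{X_1}+R_1+\dv\theta)\big)\le cad^2.\]
This proves the claim.

For a large constant $a$ we thus get nonzero sections $P_0,P_1$ of $L$, one in each ideal. Put $P=P_0P_1$. At every point, $\|q_0\|\lesssim\|q\|^{1/2}$ or $\|q_1\|\lesssim\|q\|^{1/2}$. By Lemma \ref{thin}, $\|P\|\lesssim\|q\|^{5d}$ outside sets whose measure tends to zero. Lemma \ref{hop}(b) gives $5d\,H\cdot T\le(2aA+4dH)T$, which is \eqref{big}.
\end{proof}

\section{Invariant surfaces}\label{inv}

\begin{proof}[Proof of Lemma \ref{surf}]
Write $Y\sim jA+G$. Then $j=O(1)$, and $0\le AHY\le AH\dv P$ gives $|\deg G|=O(d^2)$. The Hodge index theorem gives $G^2\le cd^3$.

If $Y$ is not invariant under $\cF$, then $T$ is supported on the tangency curve. This has class $Y(Y+u+\deg g\,H)$, so its image has degree $O(d^2)$ and we are done. Assume $Y$ is invariant.

The projection $Y\to S$ is \'etale outside a curve of class $Y(Y+K_{X_1/S})$. This curve has $H$-degree $O(d^2)$ and $A$-degree $O(d^3)$. By \eqref{fit}, its image and $S\cap\cD$ lie on a divisor $\Sigma\in|O(d)H|$. Let $Y^\circ$ be the smooth locus of $Y\setminus\pi^{-1}\cD$. Separating the part over $\Sigma$, and using adjunction on $\Sigma_{\rm red}$, we bound its Euler number:
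\[e(Y^\circ)\le j\,e(S\setminus\Sigma)+2(A+H)\cdot Y\cdot\Sigma\le cd^3.\]
By Siu's decomposition we may treat separately currents with no mass on curves and algebraic leaves.

Suppose $T$ has no mass on curves. Lift it to a resolution $\tilde Y$ on which the induced foliation $\cG$ has reduced singularities. Brunella shows that $N_\cG\cdot T\ge0$ for every diffuse invariant closed positive current of such a foliation \cite[proof of Th\'eor\`eme 2]{Bru}. The map $T_\cG\to\cO(-1)$ vanishes on a divisor contained in the ramification divisor of $\tilde Y\to S$. Since $K_\cG=K_{\tilde Y}+N_\cG$, the class $u-K-N_\cG$ is effective. So $u\cdot T\ge K\cdot T$, and \eqref{big} holds.

It remains to bound by $O(d^2)$ the total degree of any finite set of algebraic leaves $\ell_i\subset Y$ that do not lie over $\Sigma$ and satisfy $A\cdot\ell_i\le\frac d{10}\deg\ell_i$. Away from $\cD$ the foliation $\cF$ is regular, so the singular locus of $Y$ is a union of leaves there. Hence the curves $\ell_i^\circ=\ell_i\setminus\pi^{-1}\cD$ are smooth, disjoint, closed in $Y^\circ$, and immersed in $S$. Thus
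\[-e(\ell_i^\circ)\le(u+\cD)\cdot\ell_i\le(\tfrac d{10}+c)\deg\ell_i.\]

Let $(\bar Y,E)$ be a simple normal crossing compactification of $Y^\circ\setminus\bigcup\ell_i$ that maps to $S$. The divisor $E$ is connected, since it contains the preimage of the ample divisor $S\cap\cD$ and each of its noncontracted curves meets this preimage. Let $(Y_1,E_1)$ be a log minimal model, and let $\mathcal P$ be the pull-back of $K_{Y_1}+E_1$ to $\bar Y$. A curve contracted on the way is either in the boundary, or is a smooth rational curve meeting the boundary in at most one point. So the Euler number of the open part does not increase. The orbifold Bogomolov--Miyaoka--Yau inequality $(K_{Y_1}+E_1)^2\le3e(Y_1\setminus E_1)$ \cite{Lan} then gives
\begin{equation}\label{bmy}\mathcal P^2\le cd^3+3(\tfrac d{10}+c)\sum\deg\ell_i.\end{equation}

On the other hand, $\mathcal P$ is the nef part of $K+\mathrm{Ram}+E$, where $\mathrm{Ram}$ is the ramification divisor of $\bar Y\to S$. Since $K$ is nef, $\mathcal P=K+E'$ with $E'$ effective. We claim that the coefficient $b$ of $\ell=\ell_i$ in $E'$ is at least $1/2$.

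If $\ell$ is not contracted in $Y_1$, then $b=1$. Otherwise let $Y_2$ be the minimal resolution of $Y_1$. As $|K|$ is base point free, $K_{\bar Y/Y_2}\le\mathrm{Ram}$. As $\ell\not\subset\mathrm{Ram}$, the curve $\ell$ survives on $Y_2$, and $n=K_{Y_2}\cdot\ell\ge K\cdot\ell\ge2$. The pull-back of $K_{Y_1}+E_1$ to $Y_2$ is $K_{Y_2}$ plus an effective divisor containing $\ell$ with coefficient $b$. Intersecting with $\ell$ gives $0\ge n+b\ell^2\ge n-b(n+2)$. This proves the claim.

Therefore $\mathcal P^2\ge\mathcal P\cdot K\ge\frac12(d-4)\sum\deg\ell_i$. Together with \eqref{bmy}, this gives $\sum\deg\ell_i=O(d^2)$. Take for $C_Y$ the union of $\Sigma$ and the images of all such leaves.
\end{proof}

\end{document}
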